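\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\T}{\mathscr T}
\newcommand{\E}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ul}{\underline}

\begin{document}

\title{The sharp regularity condition for augmented Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we find the necessary and sufficient condition on the matrix function in an augmented Hessian equation for smooth data to give smooth solutions. For the $k$-Hessian operators with $k<n$ it is strictly weaker than the weak Ma--Trudinger--Wang condition, on which the existing theory rests. Under the new condition we prove global second derivative estimates and solve the Dirichlet problem. When it fails at a single point, we construct smooth data, with a smooth strict subsolution, for which there is no classical solution. Finally we use the same obstruction to show that the $\sigma_k$-Yamabe problem in the negative cone can have no $C^2$ solution on a closed manifold, for $3\le k\le n$ and for $k=2$, $n\ge5$.
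\end{abstract}

\maketitle

\section{Introduction}

We study augmented Hessian equations
\begin{equation}\label{eq}
\mathcal F[u]:=F(M[u])=B(\cdot,Du),\qquad M[u]:=D^2u-A(\cdot,Du),
\end{equation}
in a smooth bounded domain $\Omega\subset\R^n$, $n\ge2$. The function $A$ takes values in the space $\Sy^n$ of symmetric matrices, $B$ is positive, and both are smooth in $(x,p)\in\bar\Omega\times\R^n$. The function $F$ is defined on an open convex cone $\Gamma\subset\{r\in\Sy^n:\tr r>0\}$ containing the positive definite matrices. We always assume that $\Gamma$ and $F$ are orthogonally invariant, and that $F\in C^\infty(\Gamma)\cap C^0(\bar\Gamma)$ is concave and homogeneous of degree one, with $F_r>0$ in $\Gamma$ and $F=0$ on $\partial\Gamma$. The main examples are $F_k=\sigma_k^{1/k}$ and the quotients $(\sigma_k/\sigma_l)^{1/(k-l)}$, $l<k$, on the cones
\[
\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\},\qquad 2\le k\le n .
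\]
A function $u$ is \emph{admissible} if $M[u]\in\Gamma$. A \emph{strict subsolution} is a function $\ul u\in C^\infty(\bar\Omega)$ which is admissible and satisfies $\mathcal F[\ul u]>B(\cdot,D\ul u)$ on $\bar\Omega$.

Write $A^k=D_{p_k}A$, $A^{kl}=D^2_{p_kp_l}A$ and $A^{\eta\eta}=A^{kl}\eta_k\eta_l$. The matrix $A$ is called \emph{regular} if, for all unit vectors $\eta$,
\begin{equation}\label{MTW}
A^{\eta\eta}|_{\eta^\perp}\ge0 ,
\end{equation}
where we restrict a quadratic form to the hyperplane $\eta^\perp$. This condition comes from optimal transportation \cite{MTW,TW}, and Loeper \cite{Lo} proved that it is necessary for regularity there; see also the Heinz--Lewy example in \cite{Sch}. For general operators $F$, condition \eqref{MTW} or its strict form underlies the work of Jiang and Trudinger on oblique problems \cite{JT1,JT2}, and the work on the Dirichlet problem in \cite{JTY,GJ,JT3}. To our knowledge the exact condition has not been identified outside the Monge--Amp\`ere case.

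That condition turns out to depend on the cone. For $N\in\Sy^{n-1}$ let $N\oplus\mu\in\Sy^n$ be the block diagonal matrix with last entry $\mu$, and set
\[
\Gamma'=\{N\in\Sy^{n-1}:\ N\oplus\mu\in\Gamma\ \text{for some }\mu\in\R\}.
\]
We assume $\Gamma'\ne\Sy^{n-1}$, which only excludes uniformly elliptic operators. We call $A$ \emph{$\Gamma$-regular} if
\begin{equation}\label{Greg}
A^{\eta\eta}(x,p)|_{\eta^\perp}\in\overline{\Gamma'}\qquad\text{for all }(x,p)\text{ and all unit vectors }\eta,
\end{equation}
and \emph{strictly $\Gamma$-regular} if these matrices lie in $\Gamma'$. Since $\Gamma_k'=\Gamma_{k-1}$, we recover \eqref{MTW} when $k=n$. When $k=2$, \eqref{Greg} is the scalar inequality
\[
\tr A^{\eta\eta}\ge A^{\eta\eta}_{ij}\eta_i\eta_j .
\]
For example, $A=\sqrt{1+|p|^2}\,S(x)$ is strictly $\Gamma$-regular whenever $S\in\Gamma$, but it is regular only when $S\ge0$. For the global estimates we also need a constant $C_0$ such that
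\begin{equation}\label{cone}
(N+\epsilon I)\oplus(C_0/\epsilon)\in\Gamma\qquad\text{whenever } N\in\overline{\Gamma'},\ |N|\le1,\ 0<\epsilon\le1,
\end{equation}
where $|N|$ is the operator norm. This holds for every $\Gamma_k$ (Lemma \ref{L-cone}).

Our main result is Theorem \ref{T-iff}. Under growth conditions used only for the solution and gradient bounds, and for $B$ convex in $p$, it states that \emph{the Dirichlet problem for \eqref{eq} is classically solvable for all data admitting a strict subsolution if and only if $A$ is $\Gamma$-regular}.

The best known equation violating \eqref{Greg} is the $\sigma_k$-Yamabe equation in the negative cone. Gursky and Viaclovsky \cite{GV} solved a family of perturbations of it on closed manifolds and left the equation itself open. Sheng, Trudinger and Wang \cite{STW} showed that local second derivative estimates fail. Li and Nguyen \cite{LN} obtained a Lipschitz viscosity solution on closed manifolds, and singular solutions of the Loewner--Nirenberg problem in Euclidean domains were found in \cite{LN,LNX}. We show in Theorem \ref{T-Yam} that \emph{on a closed manifold there may be no $C^2$ solution, although the conformal class contains smooth admissible metrics}. We know of no earlier closed example. The cases $k=2$, $n=3,4$ are not covered.

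The paper is arranged as follows. In Section \ref{S2} we turn \eqref{Greg} into an inequality for the linearized operator and build a barrier from it. Section \ref{S3} contains the second derivative estimates: the reduction to the boundary in Theorem \ref{T-glob}, an interior estimate in the strict case in Theorem \ref{T-int}, and the boundary estimate in Theorem \ref{T-bdy}. In Section \ref{S4} we add a gradient estimate and prove the existence result, Theorem \ref{T-ex}. In Section \ref{S5} we prove the necessity of \eqref{Greg} by a mountain pass argument, and then treat the conformal problem.

\section{Barrier constructions}\label{S2}

We first record some elementary facts. Put $F^{ij}=F_{r_{ij}}$ and $\T=\sum F^{ii}$. Concavity and homogeneity give, for $r\in\Gamma$ and $s\in\bar\Gamma$,
\begin{equation}\label{dual}
F(r+s)\ge F(r)+F(s),\qquad F^{ij}(r)s_{ij}\ge F(s)\ge0 .
\end{equation}
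In particular $\T\ge F(I)>0$.

The set $\Gamma'$ is an open, convex, orthogonally invariant cone, stable under addition of non-negative matrices. Its elements have positive trace, for otherwise openness and averaging would give $-I\in\Gamma'$. Write $r'=r|_{e_n^\perp}$. If $r\in\Gamma$, then averaging $r$ with its reflection in $e_n^\perp$ gives
\begin{equation}\label{restr}
r'\oplus r_{nn}\in\Gamma,\qquad F(r'\oplus r_{nn})\ge F(r).
\end{equation}
Thus every restriction of $r\in\Gamma$ to a hyperplane lies in $\Gamma'$. In the other direction, every $r\in\Sy^n$ satisfies
\begin{equation}\label{block}
r\ge(r'-\epsilon I)\oplus\Big(r_{nn}-\epsilon^{-1}\sum_{\alpha<n}r_{\alpha n}^2\Big),\qquad\epsilon>0 .
\end{equation}
So if $r'\in\Gamma'$, then $r+\mu e_n\otimes e_n\in\Gamma$ for large $\mu$, locally uniformly in $r$.

\begin{Lemma}\label{L-cone}
The cones $\Gamma_k$, $2\le k\le n$, satisfy \eqref{cone} with $C_0=4$.
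\end{Lemma}

\begin{proof}
Let $\lambda\in\bar\Gamma_{k-1}\subset\R^{n-1}$ be the eigenvalues of $N$ and put $\mu_i=\lambda_i+\epsilon$. Then $\mu\in\Gamma_{k-1}$ and $|\mu_i|\le2$. The numbers $s_i=\partial_i\sigma_{k-1}(\mu)$ are positive, and $\sum s_i\lambda_i\ge0$ by G\r{a}rding's inequality. Hence, at $\mu$,
\[
(k-1)\sigma_{k-1}=\sum s_i\mu_i\ge\epsilon\sum s_i,\qquad
\sigma_1\sigma_{k-1}-k\sigma_k=\sum s_i\mu_i^2\le4\sum s_i .
\]
It follows that $\sigma_k(\mu,4/\epsilon)=\sigma_k(\mu)+4\sigma_{k-1}(\mu)/\epsilon>0$. The lower symmetric functions of $(\mu,4/\epsilon)$ are clearly positive.
\end{proof}

\begin{Lemma}\label{L-key}
Let $(x,p)$ range over a compact set and let $F^{ij}$ be evaluated at any point of $\Gamma$.

{\rm(i)} If $A$ is $\Gamma$-regular and \eqref{cone} holds, there is a constant $C$ such that
\begin{equation}\label{key}
F^{ij}A^{kl}_{ij}\eta_k\eta_l\ge-\epsilon\T|\eta|^2-\frac C\epsilon F^{ij}\eta_i\eta_j\qquad\text{for all }\eta\in\R^n,\ 0<\epsilon\le1 .
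\end{equation}

{\rm(ii)} If $A$ is strictly $\Gamma$-regular, there are positive constants $\delta$ and $C$ such that
\begin{equation}\label{keys}
F^{ij}A^{kl}_{ij}\eta_k\eta_l\ge\delta\T|\eta|^2-CF^{ij}\eta_i\eta_j\qquad\text{for all }\eta\in\R^n .
\end{equation}
\end{Lemma}

\begin{proof}
We may take $\eta=e_n$. In case (i) let $\Lambda\ge1$ bound $|A^{\eta\eta}|$ and put $S=A^{\eta\eta}/\Lambda$. By \eqref{block} and \eqref{cone},
\[
S+2\epsilon I+\frac{C_0+2}{\epsilon}\,e_n\otimes e_n\ge(S'+\epsilon I)\oplus\frac{C_0}\epsilon\in\Gamma .
\]
Now apply \eqref{dual} and replace $\epsilon$ by $\epsilon/2\Lambda$. In case (ii), compactness gives $A^{\eta\eta}-\delta I+C\eta\otimes\eta\in\Gamma$, and \eqref{dual} applies again.
\end{proof}

Inequality \eqref{key} was derived from \eqref{MTW} in \cite[(2.3)]{JT2}. It is all that the barrier construction there requires, as we now recall. For an admissible solution $u$ of \eqref{eq} put $w=M[u]$, evaluate $F^{ij}$ at $w$, and let
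\[
\Lc v=F^{ij}\big(v_{ij}-A^k_{ij}v_k\big)-B^kv_k,\qquad B^k=D_{p_k}B ,
\]
with coefficients taken at $(x,Du)$.

\begin{Lemma}\label{L-bar}
Assume \eqref{cone}, that $A$ is $\Gamma$-regular and that $B$ is convex in $p$. Let $u\in C^2(\bar\Omega)$ be an admissible solution and $\ul u$ a strict subsolution of \eqref{eq}. Then there are positive constants $K$ and $\delta$, depending on $F,A,B,\Omega,\ul u$ and $|u|_{1;\Omega}$, such that $\Phi=e^{K(\ul u-u)}-1$ satisfies
\begin{equation}\label{bar}
\Lc\Phi\ge\delta\T\quad\text{in }\Omega .
\end{equation}
\end{Lemma}

\begin{proof}
Let $v=\ul u-u$. Choose $\delta_0>0$ such that $M[\ul u]-2\delta_0I\in\Gamma$ and $F(M[\ul u]-2\delta_0I)\ge B(\cdot,D\ul u)$. By the concavity of $F$ and the convexity of $B$,
\[
F^{ij}(M[\ul u]-w)_{ij}\ge2\delta_0\T+B^kv_k .
\]
Taylor's formula and \eqref{key}, with $\epsilon$ small, then give
\[
\Lc v\ge2\delta_0\T+\int_0^1(1-s)F^{ij}A_{ij}^{kl}(\cdot,Du+sDv)v_kv_l\,ds\ge\delta_0\T-KF^{ij}v_iv_j
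\]
for some $K>0$. Hence $\Lc\Phi\ge\delta_0Ke^{Kv}\T$.
\end{proof}

\section{Second derivative estimates}\label{S3}

In this section $C$ denotes constants depending on $F,\Omega,\ul u$, $|u|_{1;\Omega}$ and the $C^2$ norms of $A$ and $B$ on a corresponding compact set. They may also depend on positive lower bounds for $B$ and $\mathcal F[\ul u]-B(\cdot,D\ul u)$.

At a given point we may choose axes so that $w$ is diagonal, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Then $F^{ij}$ is diagonal, $F^{11}\le\dots\le F^{nn}$, and $|\lambda_i|\le n\lambda_1$. Put $\E=\sum F^{ii}\lambda_i^2$. Differentiating \eqref{eq} once, we obtain
\begin{equation}\label{once}
\Lc u_k=F^{ij}D_{x_k}A_{ij}+D_{x_k}B,\qquad|\Lc u_k|\le C\T,\qquad \Lc\big(\tfrac12|Du|^2\big)\ge\tfrac12\E-C\T .
\end{equation}
Suppose that $\lambda_1\ge1$ and that $B$ is convex in $p$. Differentiating twice in the direction $e_1$, and using $u_{k1}=\lambda_1\delta_{k1}+A_{k1}$, we get
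\[
\Lc u_{11}\ge Q+\lambda_1^2F^{ij}A^{11}_{ij}-C\lambda_1\T,\qquad Q:=-F^{ij,kl}D_1w_{ij}D_1w_{kl}\ge0 .
\]
By \eqref{once} we also have $\Lc[A_{11}(\cdot,Du)]\le C\E+C\lambda_1\T$. Therefore
\begin{equation}\label{twice}
\Lc w_{11}\ge Q+\lambda_1^2F^{ij}A^{11}_{ij}-C\E-C\lambda_1\T .
\end{equation}

\subsection{Global and interior estimates}

For regular $A$, the proof of \cite[Theorem 3.1]{JT2} relies on the bound $F^{ij}A^{11}_{ij}\ge-CF^{11}$, which is stronger than \eqref{key} and is not available here. We use instead \eqref{key} with $\epsilon$ of order $1/\lambda_1$. The third derivatives are handled as in \cite{CW,JT2}.

\begin{Theorem}\label{T-glob}
Assume \eqref{cone}, that $A$ is $\Gamma$-regular, that $B$ is convex in $p$, and that \eqref{eq} has a strict subsolution $\ul u$. Then every admissible solution $u\in C^4(\Omega)\cap C^2(\bar\Omega)$ satisfies
\[
\sup_\Omega|D^2u|\le C\big(1+\sup_{\partial\Omega}|D^2u|\big).
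\]
\end{Theorem}

\begin{proof}
For constants $a\le1\le b$, consider
\[
\log w_{\xi\xi}+\tfrac a2|Du|^2+b\Phi,\qquad x\in\bar\Omega,\ |\xi|=1,\ w_{\xi\xi}>0 .
\]
It suffices to bound $\lambda_1$ at an interior maximum. We may assume that $w$ is diagonal there, that $\xi=e_1$, and that $\lambda_1\ge L$ for a constant $L\ge1$ to be chosen. Until $a,L,b$ are fixed, $C$ does not depend on them.

Taking $\epsilon=L/\lambda_1$ in \eqref{key}, we find
\[
\lambda_1F^{ij}A^{11}_{ij}\ge-L\T-\frac CLF^{11}\lambda_1^2\ge-L\T-\frac CL\E .
\]
With \eqref{bar}, \eqref{once} and \eqref{twice}, the maximum principle gives
\begin{equation}\label{main}
0\ge\frac Q{\lambda_1}-\sum_iF^{ii}\frac{(D_iw_{11})^2}{\lambda_1^2}+\Big(\frac a2-\frac CL\Big)\E+(b\delta-L-C)\T .
\end{equation}
The vanishing of the first derivatives gives
\begin{equation}\label{crit}
(D_iw_{11})^2/\lambda_1^2\le Ca^2\lambda_i^2+Cb^2 .
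\end{equation}
We claim that
\begin{equation}\label{third}
\sum_iF^{ii}\frac{(D_iw_{11})^2}{\lambda_1^2}\le\frac Q{\lambda_1}+C\Big(a^2+\frac{b^2}{\lambda_1^2}\Big)\E+C\T .
\end{equation}

If $\lambda_n\le-\lambda_1/3$, then $\E\ge F^{nn}\lambda_n^2\ge\lambda_1^2\T/9n$, and \eqref{third} follows from \eqref{crit}.

Otherwise let $J=\{i:F^{ii}>4F^{11}\}$. The terms with $i\notin J$ are bounded by \eqref{crit}, since $F^{11}\le\E/\lambda_1^2$. For the others, the formula for the second derivatives of a symmetric function \cite{An,Ge} and concavity give
\[
\frac Q{\lambda_1}\ge\frac2{\lambda_1}\sum_{i\in J}\frac{F^{ii}-F^{11}}{\lambda_1-\lambda_i}(D_1w_{1i})^2\ge\frac98\sum_{i\in J}F^{ii}\frac{(D_1w_{1i})^2}{\lambda_1^2}.
\]
Since $|D_1w_{1i}-D_iw_{11}|\le C\lambda_1$, we have $\frac98(D_1w_{1i})^2\ge(D_iw_{11})^2-C\lambda_1^2$. This proves \eqref{third}.

Combining \eqref{main} and \eqref{third}, we obtain
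\[
0\ge\Big(\frac a2-Ca^2-\frac CL-\frac{Cb^2}{\lambda_1^2}\Big)\E+(b\delta-L-C)\T .
\]
Fix $a$ small, then $L$ large, and then $b$ large. The bound for $\lambda_1$ follows.
\end{proof}

\begin{remark}
No boundary condition is used in Theorem \ref{T-glob}, so it also reduces oblique problems to boundary estimates. The proof is unchanged if $A$ and $B$ depend on $u$, provided that they are evaluated at $u$ in the definition of a strict subsolution, as in \cite{JT2}. The additional terms in \eqref{twice} are $O(\lambda_1\T)$.
\end{remark}

In the strict case there is a local estimate, as in \cite{MTW,JT1}. It needs neither \eqref{cone} nor a subsolution.

\begin{Theorem}\label{T-int}
Let $A$ be strictly $\Gamma$-regular and $B$ convex in $p$. Then every admissible solution $u\in C^4(\Omega)\cap C^1(\bar\Omega)$ of \eqref{eq} satisfies $\sup_{\Omega'}|D^2u|\le C$ for $\Omega'\Subset\Omega$, where $C$ depends on $F,A,B,\Omega,\Omega'$ and $|u|_{1;\Omega}$.
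\end{Theorem}

\begin{proof}
Let $\zeta\in C^\infty_0(\Omega)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $\Omega'$. Consider a maximum of $\zeta^2w_{\xi\xi}+\frac a2|Du|^2$. We may assume that $\xi=e_1$ and $\zeta^2\lambda_1\ge1$ there. Then $\zeta D_iw_{11}=-2\zeta_i\lambda_1-a\zeta^{-1}u_ku_{ki}$, so that
\[
4\zeta F^{ii}\zeta_iD_iw_{11}\ge-\tfrac a4\E-C(\lambda_1+a\zeta^{-2})\T .
\]
From \eqref{keys}, \eqref{once} and \eqref{twice} we obtain
\[
0\ge\delta\zeta^2\lambda_1^2\T+\big(\tfrac a4-C\big)\E-C(\lambda_1+a\zeta^{-2})\T .
\]
Taking $a$ large and multiplying by $\zeta^2/\T$, we get $\zeta^2\lambda_1\le C$.
\end{proof}

\subsection{Estimates on the boundary}

We follow \cite{CNS} for the mixed derivatives and the method of Trudinger \cite{Tr} for the double normal derivative. Condition \eqref{Greg} is exactly the concavity that the latter method requires.

\begin{Theorem}\label{T-bdy}
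Under the hypotheses of Theorem \ref{T-glob}, suppose that $u=\ul u$ on $\partial\Omega$. Then $\sup_\Omega|D^2u|\le C$.
\end{Theorem}

\begin{proof}
By Theorem \ref{T-glob} it suffices to bound $D^2u$ on $\partial\Omega$. At an interior maximum of $\ul u-u$ we would have $M[u]\ge M[\ul u]$, which is impossible. Hence $v:=u-\ul u\ge0$ and $\Phi\le0$.

Let $d$ be the distance to $\partial\Omega$, let $\nu=Dd$, and put $s(x)=v_\nu(x)\in[0,C]$. On $\partial\Omega$ we have $Dv=s\nu$, and the tangential part of $w$ is $N(x,s(x))$, where
\[
N(x,s)=\big[D^2\ul u+sD^2d-A(x,D\ul u+s\nu)\big]\big|_{\nu^\perp}.
\]
In particular the tangential second derivatives are bounded.

Take a boundary point as origin, with $e_n=\nu(0)$, and write $\partial\Omega$ locally as $x_n=\rho(x')$. We shall use the following fact. Suppose that $\psi(0)=0$, that $\psi\le C|x|^2$ on $\partial\Omega\cap B_r$, and that $\psi\le C$ and $\Lc\psi\ge-C\T$ in $\Omega\cap B_r$, for a fixed $r$. Then
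\begin{equation}\label{hopf}
\psi_n(0)\le C .
\end{equation}
Indeed, by \eqref{bar} and the maximum principle, $\psi-b_1|x|^2+b_2\Phi\le0$ in $\Omega\cap B_r$ for $b_2\gg b_1\gg1$, with equality at the origin.

For $\alpha<n$ let $X=D_\alpha+\sum_{\beta<n}\rho_{\alpha\beta}(0)(x_\beta D_n-x_nD_\beta)$. Then $|Xv|\le C|x|^2$ on $\partial\Omega$. The Jacobian of $X$ is skew symmetric, while $F^{ij}w_{jm}$ is symmetric in $i,m$. Hence \eqref{once} gives $|\Lc(Xv)|\le C\T$. Applying \eqref{hopf} to $\pm Xv$, we bound $u_{\alpha n}(0)$. Since $\tr w>0$, it remains to bound $w_{\nu\nu}$ from above.

Consider the open convex set
\[
\mathcal K=\{(N,\beta)\in\Sy^{n-1}\times\R:\ N\oplus\mu\in\Gamma\text{ and }F(N\oplus\mu)>\beta\text{ for some }\mu\},
\]
and put $\gamma(N,\beta)=\sup\{t:(N-tI,\beta)\in\mathcal K\}$. The function $\gamma$ is finite, concave and orthogonally invariant, and it is positive exactly on $\mathcal K$. It is non-increasing in $\beta$. By \eqref{dual} it does not decrease when an element of $\overline{\Gamma'}$ is added to $N$. By \eqref{restr} and $F_r>0$, we have $(r',F(r))\in\mathcal K$ for all $r\in\Gamma$. Set
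\[
\beta(x,s)=B(x,D\ul u+s\nu),\qquad m(x)=\gamma\big(N(x,s(x)),\beta(x,s(x))\big).
\]

It suffices to prove that $m\ge c$ on $\partial\Omega$, for a controlled constant $c>0$. For then $(w'-\frac c2I,B)$ lies in a fixed compact subset of $\mathcal K$, so that $F((w'-\frac c2I)\oplus\mu)>B$ for a controlled $\mu$. By \eqref{block} this forces $w_{\nu\nu}\le\mu+C/c$.

Since $\ul u$ is a subsolution, $\gamma(N(x,0),\beta(x,0))\ge c_0>0$ on $\partial\Omega$. Take the origin at a minimum point of $m$ and put $s_0=s(0)$. We may assume that $m(0)<c_0/2$. Let $\ell\ge\gamma$ be an affine function which agrees with $\gamma$ at $(N(0,s_0),\beta(0,s_0))$. Its coefficients are bounded, and it inherits both monotonicity properties of $\gamma$. Using a smooth local orthonormal tangent frame, define
\[
h(x,s)=\ell\big(N(x,s),\beta(x,s)\big).
\]
As $N_{ss}=-A^{\nu\nu}|_{\nu^\perp}$, condition \eqref{Greg} and the convexity of $B$ show that $h$ is concave in $s$.

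We have $h(0,0)\ge c_0$ and $h(0,s_0)<c_0/2$. Hence $s_0>0$ and $h_s(0,s_0)\le-c_0/2s_0$. So $h_s(x,s_0)\le-1/C$ in a boundary neighbourhood of controlled size. There
\[
h(0,s_0)=m(0)\le m(x)\le h(x,s(x))\le h(x,s_0)+h_s(x,s_0)(s(x)-s_0).
\]
It follows that, for a bounded vector $\xi\in\R^{n-1}$,
\[
v_n(x)\le s(x)\le s_0+\frac{h(x,s_0)-h(0,s_0)}{-h_s(x,s_0)}\le s_0+\xi\cdot x'+C|x|^2 .
\]
Applying \eqref{hopf} to $v_n-s_0-\xi\cdot x'$, we obtain $u_{nn}(0)\le C$. Thus $w(0)$ is bounded, and $F(w(0))$ has a positive lower bound. So $w(0)$ lies in a fixed compact subset of $\Gamma$, and $m(0)\ge c$.
\end{proof}

\section{Existence theorems}\label{S4}

To apply Theorem \ref{T-bdy} we need bounds for $u$ and $Du$. We assume that, uniformly in $x$,
\begin{equation}\label{growA}
\tr A\ge-\mu_0\sqrt{1+|p|^2},\qquad |A|+|D_xA|+|p||D_pA|=o(|p|^2)\ \text{ as }|p|\to\infty,
\end{equation}
for some constant $\mu_0$, and that
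\begin{equation}\label{growB}
|D_xB|+|p||D_pB|=o(|p|^2)\ \text{ as }|p|\to\infty .
\end{equation}
These conditions are used only in the next lemma; compare the gradient estimates in \cite{JT1}.

\begin{Lemma}\label{L-grad}
Assume \eqref{growA} and \eqref{growB}. Let $u\in C^3(\bar\Omega)$ be an admissible solution of \eqref{eq} which agrees on $\partial\Omega$ with a strict subsolution $\ul u$. Then $|u|_{1;\Omega}\le C$, where $C$ depends on $F,A,B,\Omega$ and $\ul u$.
\end{Lemma}

\begin{proof}
Let $\bar u$ solve $\Delta\bar u=-\mu_0\sqrt{1+|D\bar u|^2}$ with $\bar u=\ul u$ on $\partial\Omega$; see \cite[Chapter 15]{GT}. Since $\tr w>0$, the function $u-\bar u$ has no interior maximum. Thus $\ul u\le u\le\bar u$, which bounds $u$ in $\Omega$ and $Du$ on $\partial\Omega$.

Let $\phi(z)=-\frac12\log(1+\sup u-z)$, so that $\phi''=2\phi'^2$ and $1/C\le\phi'(u)\le1$. At an interior maximum of $\log|Du|+\phi(u)$ we have $u_ku_{ki}=-\phi'|Du|^2u_i$. Therefore
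\[
0\ge\frac{F^{ij}u_{ki}u_{kj}+u_k\Lc u_k}{|Du|^2}+\phi'\Lc u .
\]
Suppose that $|Du|$ is large there. Then $\lambda_n\le-\phi'|Du|^2+o(|Du|^2)$. Since $F^{nn}\ge\T/n$, it follows that $F^{ij}u_{ki}u_{kj}\ge|Du|^4\T/C$. On the other hand, $u_k\Lc u_k=o(|Du|^3)\T$ by \eqref{once}, and
\[
\Lc u=B+F^{ij}(A_{ij}-A_{ij}^ku_k)-B^ku_k\ge-o(|Du|^2)\T .
\]
This is a contradiction.
\end{proof}

\begin{Theorem}\label{T-ex}
Assume \eqref{cone}, \eqref{growA} and \eqref{growB}, that $A$ is $\Gamma$-regular and that $B$ is convex in $p$. If $\ul u$ is a strict subsolution of \eqref{eq}, then there is a unique admissible solution $u\in C^\infty(\bar\Omega)$ with $u=\ul u$ on $\partial\Omega$.
\end{Theorem}

\begin{proof}
Replace $B$ by $B_t=tB+(1-t)\mathcal F[\ul u]$, $0\le t\le1$. For $t=0$ the function $\ul u$ is a solution. The linearized operator has no term of order zero, so the set of $t$ for which the problem is solvable is open, and it contains some $t_0>0$.

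For $t\in[t_0,1]$ the function $\ul u$ is a strict subsolution, uniformly in $t$. Lemma \ref{L-grad} and Theorem \ref{T-bdy} give uniform $C^2$ bounds, so that $M[u]$ stays in a compact subset of $\Gamma$. The global $C^{2,\alpha}$ estimates of Evans and Krylov and the Schauder theory \cite{GT,Kr} then show that the set is closed in $[t_0,1]$. Uniqueness follows from the maximum principle.
\end{proof}

\section{Nonexistence theorems}\label{S5}

Both results of this section come from \eqref{restr}. The maximum of two subsolutions has a crease. A smooth admissible function which follows such a crease must take the intermediate slopes across it, and its restriction to the crease must be admissible at those slopes too.

\subsection{Necessity of $\Gamma$-regularity}

The first theorem needs neither \eqref{cone} nor any growth condition.

\begin{Theorem}\label{T-non}
Suppose that \eqref{Greg} fails at a point $(x_0,p_0)$. Let $B$ be a sufficiently small positive constant or, if $F=F_k$, any smooth positive function. Then on every sufficiently small ball $\Omega$ centred at $x_0$ there is a strict subsolution $\ul u$ of \eqref{eq} such that no admissible solution $u\in C^2(\Omega)\cap C^0(\bar\Omega)$ agrees with $\ul u$ on $\partial\Omega$.
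\end{Theorem}

\begin{proof}
We may assume that $x_0=0$ and that $S:=A^{nn}(0,p_0)'\notin\overline{\Gamma'}$. Fix $\delta>0$ with $S+3\delta I\notin\overline{\Gamma'}$. The radius $r$ of $\Omega$ is chosen last, and no other constant depends on it.

\emph{Step 1: two subsolutions and a test function.} For $a,R>0$ put
\begin{align*}
\rho&=x_n+\tfrac12A^n(0,p_0)'x'\cdot x',\\
q&=p_0\cdot x+\tfrac12\big[A(0,p_0)'+\tfrac{a^2}2(S+2\delta I)\big]x'\cdot x'+\tfrac R2x_n^2,
\end{align*}
and let $u^\pm=q\pm a\rho$. By Taylor's formula, $M[u^\pm](0)'=a^2\delta I+o(a^2)$. Fix $a$ small, and then $R$ so large that $M[u^\pm](0)$ is positive definite. If $F=F_k$, then $\mathcal F[u^\pm](0)\to\infty$ as $R\to\infty$. So in either case of the theorem we can arrange that $u^\pm$ are strict subsolutions near the origin.

Let $\theta=a^2\delta/4$ and $\phi=q+\theta|x'|^2-\Lambda x_n^2$. Then $M[\phi](0)'=\frac{a^2}2(S+3\delta I)$. We claim that, for large $\Lambda$,
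\begin{equation}\label{badtest}
M[\phi](0)|_{\eta^\perp}\notin\overline{\Gamma'}\qquad\text{for every unit vector }\eta .
\end{equation}
Suppose that this fails for some $\eta_j$ and $\Lambda_j\to\infty$. Taking traces, we get $\Lambda_j(1-(\eta_j\cdot e_n)^2)\le C$, so a subsequence of $\eta_j$ tends to $\pm e_n$. The restriction to $\eta_j^\perp$ remains in $\overline{\Gamma'}$ when $\Lambda_j$ is replaced by $0$. In the limit we obtain $S+3\delta I\in\overline{\Gamma'}$, a contradiction. Fix $\Lambda>0$ so that \eqref{badtest} holds.

\emph{Step 2: the boundary data.} Let
\[
g=q+a\sqrt{\rho^2+r^6},\qquad\ul u=g-K(r^2-|x|^2),\qquad\bar u=g+K(r^2-|x|^2).
\]
The gradient of $g$ is bounded, and $D^2g$ is the sum of a bounded matrix and a non-negative multiple of $D\rho\otimes D\rho$. Fix $K\ge\theta$ large and let $Kr\le1$. Then $M[\ul u]\ge KI$, and $\ul u$ is a strict subsolution. Also $M[\bar u]$ is negative on a hyperplane, so it is nowhere in $\Gamma$.

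Suppose that $u\in C^2(\Omega)\cap C^0(\bar\Omega)$ is an admissible solution with $u=g$ on $\partial\Omega$. Comparing at interior extrema, we find
\begin{equation}\label{sand}
|u-g|\le K(r^2-|x|^2),\qquad u\ge\max(u^+,u^-)=q+a|\rho| .
\end{equation}

\emph{Step 3: a gradient bound.} We show that
\begin{equation}\label{lip}
|(Du-p_0)\cdot\xi|\le a|\xi_n|+Cr|\xi|\qquad\text{in }\Omega,\text{ for all }\xi\in\R^n .
\end{equation}
Let $H(\xi)=p_0\cdot\xi+a|\xi_n|+C_1r|\xi|$. If $C_1$ is large, \eqref{sand} gives $u(x)-u(y)\le H(x-y)$ whenever $x$ or $y$ is on $\partial\Omega$. Suppose that, for a constant $L\le1/r$, the function
\[
u(x)-u(y)-H(x-y)-L|x-y|(r^2-|x|^2)
\]
has a positive maximum. Then $x$ and $y$ are distinct interior points. Varying $y$ shows that $Du(y)$ is bounded. Translating $x$ and $y$ together gives
\[
|Du(x)-Du(y)|\le2|x-y|,\qquad D^2u(y)\ge D^2u(x)+2L|x-y|I .
\]
Hence $M[u](y)\ge M[u](x)+(2L-C)|x-y|I$, with $C$ independent of $L$. For a large fixed $L$ this contradicts \eqref{dual} and the Lipschitz continuity of $B$. So the function is non-positive, and \eqref{lip} follows.

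\emph{Step 4: the function $\Psi$.} Let $D$ be the concentric ball of radius $r_1$, where $K(r^2-r_1^2)=\theta r^2/4$. Note that $r_1^2\ge\frac34r^2$. For an even integer $j$ put
\[
\chi=\tfrac\theta8r^2(|x|/r_1)^j,\qquad\Psi=u-\phi+\chi,\qquad c=(K+\theta)r^2 .
\]
On the hypersurface $Z=\{\rho=0\}\cap\bar D$ we have $|x_n|\le Cr^2$. So for small $r$, \eqref{sand} gives
\begin{equation}\label{levels}
\begin{gathered}
\Psi\ge a|\rho|-\theta|x'|^2\ \text{ in }\bar D,\\
\Psi\le c-\tfrac\theta2r^2\ \text{ on }Z,\qquad\Psi\le-\tfrac\theta4r^2\ \text{ on }Z\cap\partial D .
\end{gathered}
\end{equation}
At points of $\partial D$ where $\Psi\le2c$, the first inequality gives $|x_n|\le Cr^2$. There \eqref{lip} yields $x\cdot D\Psi\ge(j\theta/8-C)r^2$, with $C$ independent of $j$. Fixing $j$ large, we obtain
\begin{itemize}
\item[(a)] $x\cdot D\Psi>0$ on $\partial D\cap\{\Psi\le2c\}$.
\end{itemize}
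Since $\chi$ is convex and $|D\chi|\le Cr$, we have $M[\phi-\chi]\le M[\phi](0)+CrI$ in $\bar D$. For small $r$, \eqref{badtest} then shows that no restriction of $M[\phi-\chi]$ to a hyperplane lies in $\Gamma'$. At a critical point of $\Psi$ we have $M[u]=M[\phi-\chi]+D^2\Psi$. By \eqref{restr}, $D^2\Psi$ cannot be non-positive on a hyperplane there. Thus
\begin{itemize}
\item[(b)] at each critical point of $\Psi$ in $\bar D$, the Hessian has at least two positive eigenvalues.
\end{itemize}

\emph{Step 5: the contradiction.} Properties (a) and (b) are stable under small perturbations in $C^2(\bar D)$. We may therefore replace $\Psi$ by a nearby smooth Morse function, and $c$ by a nearby regular value, keeping \eqref{levels} up to an arbitrarily small error.

Move each point of $\bar D$ along the flow $\dot x=D\Psi$ until it first meets
\[
Y=\partial D\cup\{\Psi\ge c\}.
\]
By (a) and the choice of $c$, the flow enters $Y$ transversally. So the stopping point depends continuously on the initial point wherever it is defined. A trajectory which never meets $Y$ converges to a critical point. By (b), the initial points of such trajectories lie in a countable union of submanifolds of dimension at most $n-2$, whose projection along $e_n$ has measure zero in $\R^{n-1}$. Hence some segment $\{x'=y',\ |x_n|\le r/2\}$ with $|y'|\le r^2$ contains no such point.

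By \eqref{levels}, $\Psi>-\theta r^2/8$ on this segment, and $\Psi>c$ at its ends, which lie on opposite sides of $Z$. The flow takes the segment to a continuous path in $Y$ with the same ends, on which still $\Psi>-\theta r^2/8$. This path meets $Z$. Since $\Psi<c$ on $Z$, it does so at a point of $Z\cap\partial D$. This contradicts the last inequality in \eqref{levels}.
\end{proof}

Theorems \ref{T-ex} and \ref{T-non} together give the criterion announced in the introduction.

\begin{Theorem}\label{T-iff}
Let $\Gamma$ satisfy \eqref{cone}; for instance, let $\Gamma=\Gamma_k$ with $2\le k\le n$. Let $U\subset\R^n$ be open, and let $A\in C^\infty(U\times\R^n)$ satisfy \eqref{growA} locally uniformly in $x$. Then the following are equivalent.
\begin{itemize}
\item[(i)] $A$ is $\Gamma$-regular in $U\times\R^n$.
\item[(ii)] For every smooth domain $\Omega\Subset U$, every smooth positive $B$ which is convex in $p$ and satisfies \eqref{growB}, and every strict subsolution $\ul u$, equation \eqref{eq} has an admissible solution $u\in C^\infty(\bar\Omega)$ with $u=\ul u$ on $\partial\Omega$.
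\item[(iii)] For every ball $\Omega\Subset U$, every constant $B>0$ and every strict subsolution $\ul u$, equation \eqref{eq} has an admissible solution $u\in C^2(\Omega)\cap C^0(\bar\Omega)$ with $u=\ul u$ on $\partial\Omega$.
\end{itemize}
\end{Theorem}

\begin{proof}
Theorem \ref{T-ex} shows that (i) implies (ii), which contains (iii). Theorem \ref{T-non} shows that (iii) implies (i).
\end{proof}

\subsection{The $\sigma_k$-Yamabe problem in the negative cone}

Let $(X,g)$ be a closed Riemannian manifold of dimension $n\ge3$, with Schouten tensor $S_g=\frac1{n-2}\big(\mathrm{Ric}-\frac{R}{2(n-1)}g\big)$. For $\tilde g=e^{2u}g$ we have
\[
-S_{\tilde g}=W_g[u]:=\nabla^2u-du\otimes du+\tfrac12|du|^2g-S_g .
\]
The problem is to find $\tilde g$ with $-\tilde g^{-1}S_{\tilde g}\in\Gamma_k$ and $\sigma_k(-\tilde g^{-1}S_{\tilde g})$ constant. After scaling, it reads
\begin{equation}\label{yam}
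F_k(g^{-1}W_g[u])=e^{2u},\qquad g^{-1}W_g[u]\in\Gamma_k .
\end{equation}
The gradient terms correspond to $A=p\otimes p-\frac12|p|^2I$, for which $A^{\eta\eta}|_{\eta^\perp}=-I$. So \eqref{Greg} fails for every $k\ge2$.

The difference of two $C^2$ solutions of \eqref{yam} has no positive local maximum. Hence a $C^2$ solution is unique and is invariant under the isometries of $g$. We shall use a symmetry to force the solution to cross a hypersurface at a forbidden slope, while a non-symmetric admissible function crosses it at another slope. Minimal hypersurfaces were used as obstructions to regularity in Euclidean domains in \cite{LNX}.

\begin{Theorem}\label{T-Yam}
Let $3\le k\le n$, or let $k=2$ and $n\ge5$. There is a smooth closed Riemannian $n$-manifold $(X,g)$ with $-g^{-1}S_g\in\Gamma_k$ for which \eqref{yam} has no $C^2$ solution. For $k\ge3$ we may take $X$ to be a hyperbolic manifold and $g$ to be independent of $k$, with $S_g$ negative definite.
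\end{Theorem}

\begin{proof}
Solvability depends only on the conformal class. So it suffices to find a metric with a smooth admissible conformal factor and no $C^2$ solution.

\emph{The case $k\ge3$.} Let $(X,g_0)$ be the double of a compact hyperbolic manifold with non-empty totally geodesic boundary. Such manifolds exist in all dimensions by \cite{Mi}. Let $\Sigma$ be a component of that boundary. Near $\Sigma$ we have $g_0=dt^2+\cosh^2t\,h$, and the reflection of the double is $t\mapsto-t$. Also $-S_{g_0}=\frac12g_0$.

Choose a smooth function equal to $t$ near $\Sigma$, and multiply it by a small $a>0$. We obtain $u_0$ with $W_{g_0}[u_0]>0$ on $X$ and
\[
W_{g_0}[u_0]=\tfrac12(1+a^2)h+\tfrac12(1-a^2)dt^2\quad\text{on }\Sigma .
\]
Fix a cutoff $\omega(t)\in[0,1]$, equal to $1$ near $0$, on whose support $W_{g_0}[u_0]\ge(\frac12+\frac{a^2}3)h+\frac14dt^2$.

Next fix $y_0\in\Sigma$ and a smooth convex function $\zeta$ on $[0,\infty)$ with $\zeta'(0)=-1$ and $\zeta=0$ on $[1,\infty)$. Put $\mu=\frac12+\frac{a^2}4$ and
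\[
\phi(y)=\mu\epsilon^2\zeta\big(\operatorname{dist}_h(y,y_0)^2/2\epsilon^2\big).
\]
Then $|\phi|_{1}=O(\epsilon)$ and $\nabla^2\phi\ge-\mu(1+O(\epsilon^2))h$, while $\nabla^2\phi=-\mu h$ at $y_0$. For $u_1=u_0+\omega\phi$ we have $W_{g_0}[u_1]=W_{g_0}[u_0]+\omega\nabla_h^2\phi+O(\epsilon)$. We fix $\epsilon$ so small that $W_{g_0}[u_1]>0$ on $X$, and that the tensor
\[
P=\nabla^2\phi-d\phi\otimes d\phi+\tfrac12(1+|d\phi|^2)h
\]
on $\Sigma$ satisfies $P>-\frac{a^2}3h$. Note that $P(y_0)=-\frac{a^2}4h$, and that the tangential part of $W_{g_0}[u_1]$ on $\Sigma$ is $P+\frac{a^2}2h$.

The connected non-compact manifold $\Sigma\setminus\{y_0\}$ carries a unit one-form $e$. The function $\tau=\tr_hP+(n-1)a^2/5$ is negative near $y_0$. Define
\[
N=-\frac{a^2}5h+\tau\,e\otimes e\ \text{ where }\tau\ge0,\qquad N=\frac{\tr_hP}{n-1}\,h\ \text{ where }\tau\le0 .
\]
Then $N$ is continuous on $\Sigma$, has the same trace as $P$, and satisfies $N>-\frac{a^2}3h$. It has at least $n-2$ negative eigenvalues at each point. Approximating $N-P$, we obtain a smooth trace-free symmetric tensor $T$ on $\Sigma$ such that
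\begin{equation}\label{PT}
P+T+\tfrac{a^2}2h>0,\qquad P+T\ \text{ has at least }n-2\text{ negative eigenvalues}.
\end{equation}

Choose $\epsilon_0>0$ so small that $W_{g_0}[u_1]-\epsilon_0dt^2>0$ on $\Sigma$ and $P+sT+\frac{a^2}2h>0$ for $-\epsilon_0\le s\le1$. Take even functions $\alpha,\beta\in C_0^\infty(\R)$ with
\[
\beta''(0)=1,\qquad-\epsilon_0\le\beta''\le1,\qquad\alpha''\ge-\epsilon_0,\qquad\alpha''=\Lambda\ \text{ on }\operatorname{supp}\beta ,
\]
where $\Lambda$ is a large constant. They exist because any even function in $C_0^\infty(\R)$ with zero integral is the second derivative of an even function in $C_0^\infty(\R)$. For small $\delta>0$ put
\[
g_\delta=g_0+2(n-2)\delta^2\beta(t/\delta)\,T,\qquad u_\delta=u_1+\delta^2\alpha(t/\delta).
\]
The perturbation of the metric and its derivatives up to second order are $O(\delta)$, apart from the second derivative in $t$. Since $T$ is trace-free, the Ricci tensor changes by $-(n-2)\beta''T+O(\delta)$ and the scalar curvature by $O(\delta)$. Hence
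\[
-S_{g_\delta}=\tfrac12g_0+\beta''(t/\delta)\,T+O(\delta).
\]
In the layer where the perturbations are supported, we therefore have
\[
W_{g_\delta}[u_\delta]=W_{g_0}[u_1]\big|_{t=0}+\beta''T+\alpha''dt^2+O(\delta).
\]
By \eqref{block}, this is positive definite if we first fix $\Lambda$ large and then take $\delta$ small. So $g=e^{2u_\delta}g_\delta$ has negative definite Schouten tensor on all of $X$.

Suppose now that $u$ is a $C^2$ solution of \eqref{yam} for the metric $g_\delta$. The reflection is an isometry of $g_\delta$, so $u_t=0$ on $\Sigma$. At a maximum point of $u-\phi$ on $\Sigma$ we obtain
\[
W_{g_\delta}[u]\big|_{T\Sigma}\le P+T+O(\delta).
\]
By \eqref{PT}, for small $\delta$ the left side is negative on a hyperplane of $T\Sigma$. On the other hand, by \eqref{restr} it lies in $\Gamma_{k-1}\subset\Gamma_2$, so its trace on each hyperplane of $T\Sigma$ is positive. This is a contradiction.

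\emph{The case $k=2$, $n\ge5$.} Let $(Y,h)$ be a closed surface of curvature $-1$. On $X=(\R/\ell\mathbb Z)\times Y\times Y\times\mathbb T^{n-5}$ consider
\[
g=dt^2+e^{2f(t)}h+e^{-2f(t)}h+g_{\rm flat},
\]
where $f\in C_0^\infty(-1,1)$ is odd and $f'(0)=2$. The period $\ell$ will be chosen large.

Where $|t|\ge1$, the eigenvalues of $-(n-1)(n-2)S_g$ are $n-3$, taken four times, and $-2$, taken $n-4$ times. For these, $\sigma_1=2n-4$ and $\sigma_2=2(n-1)$, so $-S_g\in\Gamma_2$ there. The tensor $G=\frac12g-dt^2$ also lies in $\Gamma_2$, because $n\ge5$. For $v=v(t)$ we have
\[
W_g[v]=-S_g+v'^2G+v''dt^2+v'\nabla^2t .
\]
This lies in $\Gamma_2$ on $|t|\le1$ if $v'$ is a large constant there. Elsewhere $\nabla^2t=0$, and it lies in $\Gamma_2$ provided that $|v''|$ is smaller than a fixed constant. For large $\ell$ there is a smooth $\ell$-periodic $v$ with both properties. So the conformal class contains a smooth admissible metric.

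Suppose that $u$ is a $C^2$ solution of \eqref{yam}. Any two points of a slice $\{t=\text{const}\}$ are related by a local isometry $\iota$ of $g$ which preserves $t$. Comparing $u$ with $u\circ\iota$ at a maximum of $u(t,y)-u(t,y')$, we see that $u$ depends only on $t$. The map which changes the sign of $t$ and exchanges the two copies of $Y$ is an isometry, so $u'(0)=0$. Thus $W_g[u]=-S_g$ on the tangent spaces of the slice $\Sigma=\{t=0\}$.

This slice is minimal, with scalar curvature $R_\Sigma=-4$ and second fundamental form of squared norm $4f'(0)^2=16$. By the Gauss equation,
\[
\tr_\Sigma W_g[u]=-\frac{R-2\,\mathrm{Ric}(\partial_t,\partial_t)}{2(n-2)}=-\frac{R_\Sigma+16}{2(n-2)}<0 .
\]
This contradicts \eqref{restr}.
\end{proof}

\begin{remark}
In these examples the Lipschitz viscosity solution of \cite{LN} is therefore not $C^2$. In the remaining cases $k=2$, $n=3,4$, Theorem \ref{T-non} gives singular Dirichlet problems for the same operator, but we have not constructed a closed example.
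\end{remark}

\end{document}
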